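\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,tikz}
\numberwithin{equation}{section}
\numberwithin{figure}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\newcommand{\eop}{\hfill\vrule height 6pt width 5pt depth 0pt\medskip}

\begin{document}

\title[Embedded cmc annuli that are not Delaunay]{Embedded cmc annuli that are
not Delaunay hypersurfaces, built from Twizzlers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Korevaar, Kusner and Solomon, a properly embedded annulus with
nonzero constant mean curvature in $\R^3$ is a Delaunay surface of revolution.
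We prove that this theorem is false in high dimensions. For every $n\ge10$ there
are properly embedded hypersurfaces of $\R^{n+1}$ with nonzero constant mean
curvature that are diffeomorphic to $S^{n-1}\times\R$ and lie in no half-space.
Neither end stays at a bounded distance from a line, and the examples come in
infinite dimensional families. The building block is an embedded Twizzler of
$\R^4$, that is, a constant mean curvature hypersurface invariant under a screw
motion. We multiply it by a Euclidean factor and join two copies of the product
through a round sphere. No nondegeneracy is required. We show, using the
dispersion of the Schr\"odinger group, that the Jacobi operator of $M\times\R^k$,
$k\ge7$, has a right inverse suited to the nonlinear problem for \emph{every}
constant mean curvature hypersurface $M$ of bounded geometry. The dimensions
$3\le n\le9$ are not settled here.
\end{abstract}

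\maketitle

\section{Introduction}

We begin with two schematic pictures. The first is the profile of our building
block, a chain of beads that is closed at one end. The second shows how two
copies of the block can touch the same ball without touching each other.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.85]
\draw[->,gray] (-.6,0)--(10.8,0) node[right]{$x$};
\foreach \e in {1,-1}
\draw[thick] plot[domain=0:10,samples=300]
 (\x,{\e*sqrt(.0035*\x*\x+(1-.07*\x)*sin(90*\x)*sin(90*\x))});
\node[below left] at (0,0) {$R$};
\end{tikzpicture}
\caption{Profile of an embedded Twizzler of $\R^4$. The axis of the screw motion
is far to the left, at $x=0$.}\label{beads}
\end{figure}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.75]
\foreach \h in {-1.4,0,1.4}{
 \draw[very thick] (2,\h)--(8.5,\h);
 \draw[very thick,dashed] (1.2,\h)--(-5.3,\h);}
\foreach \h in {-.7,.7}{
 \draw[very thick] (-2,\h)--(-5.3,\h);
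 \draw[very thick,dashed] (5.2,\h)--(8.5,\h);}
\draw (1.6,0) circle (.4);
\end{tikzpicture}
\caption{The two copies, solid and dashed, seen in the $(x_1,x_3)$-plane.}
\label{placement}
\end{figure}

In 1841 Delaunay \cite{De} found the surfaces of revolution with constant mean
curvature (cmc). In 1982 do Carmo and Dajczer \cite{DD} described the cmc
surfaces that are invariant under a screw motion, the \emph{Twizzlers}. In 2010
Perdomo \cite{Pe} gave a dynamical interpretation of their profile curves and
described their moduli space. Every Twizzler of $\R^3$ stays in a solid cylinder
about its axis.

In 1988 Meeks \cite{Me} proved that every properly embedded annular end with
nonzero constant mean curvature in $\R^3$ stays in a solid cylinder. In 1989
Korevaar, Kusner and Solomon \cite{KKS} proved that such an end converges to a
Delaunay surface, and that a properly embedded cmc surface of finite topology
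with two ends \emph{is} a Delaunay surface. These results are the basis of the
theory of embedded cmc surfaces, including the finite dimensionality of their
moduli spaces \cite{KMP}. In higher dimensions, Delaunay asymptotics were
obtained in hyperbolic space in \cite{KKMS}, but with cylindrical boundedness as
a hypothesis; see \cite[\S2.2]{Mz}. Breiner and Kapouleas \cite{BK} constructed
many cmc hypersurfaces of $\R^{n+1}$ with Delaunay ends. Their embedded examples
have at least three ends, and their two-ended examples are only immersed. We know
of no earlier properly embedded cmc annulus $S^{n-1}\times\R$ with nonzero mean
curvature other than the rotational ones.

In this paper the mean curvature is the divergence of a unit normal $\nu$, called
the outward normal, so the unit sphere $S^n$ has mean curvature $n$. Our main
result is the following.

\begin{thm}\label{main}
For every $n\ge10$ there are properly embedded hypersurfaces of $\R^{n+1}$, with
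mean curvature $n$ and bounded second fundamental form, that are diffeomorphic to
$S^{n-1}\times\R$ and have these properties: they lie in no half-space, and
neither of their ends stays at a bounded distance from a line. In particular they
are not Delaunay hypersurfaces. They form families parametrized continuously and
injectively by a ball of an infinite dimensional Banach space.
\end{thm}

We say that a connected, properly embedded hypersurface has \emph{bounded
geometry} if it has an embedded tubular neighborhood of fixed radius. Its second
fundamental form $A$ is then bounded. If the mean curvature is constant, all the
derivatives of $A$ are bounded too.

The building block is a Twizzler in one more dimension. There the profile is a
surface, and it can run away from the axis. Let
\[
\Phi(s,x,z,w)=(x\cos s,\ x\sin s,\ z+s,\ w)\in\R^4 .
\]

\begin{prop}\label{twizzler}
For every large $R$ there is a properly embedded plane $\Pi$ in the region
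$\{(x,z,w):x\ge R,\ |z|,|w|\le\frac54\}$ such that $\T_R=\Phi(\R\times\Pi)$ is a
hypersurface of $\R^4$ with mean curvature $2$ and bounded geometry,
diffeomorphic to $\R^3$. It is invariant under
$(x_1,x_2,x_3,x_4)\mapsto(x_1,-x_2,-x_3,-x_4)$, and it contains the point
$(R,0,0,0)$, where its outward normal is $(-1,0,0,0)$.
\end{prop}

The surface $\Pi$ is a perturbation of a surface of revolution about the
$x$-axis. To describe the latter, fix $\alpha\in(0,1)$ and write $|f|_{j,t}$ for
the $C^{j,\alpha}$ norm of $f$ on $[t-1,t+1]$, or on $[t-1,t+1]\times S^1$. Put
\[
W(t)=R^{-7/4}e^{t/4}\quad(t\le0),\qquad W(t)=(R+t)^{-7/4}\quad(t\ge0).
\]
Given a function $q(t)$, consider the system
\begin{equation}\label{ode}
x'=y\cos\sigma,\qquad y'=y\sin\sigma,\qquad
\sigma'=\cos\sigma-2y-\frac yx\sin\sigma+q .
\end{equation}
Without its last two terms, it has the solution
$(R+1+\tanh t,\ \sech t,\ -\arcsin\tanh t)$, which is the profile of a unit
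sphere. We call it the spherical solution.

\begin{lem}\label{profile}
Let $R$ be large and $|q|_{2,t}\le4W(t)$ for all $t$. Then \eqref{ode} has exactly
one solution such that $x\to R$, $e^{-t}y\to2$ and
$|\sigma-\frac\pi2|\le e^{t/4}$ as $t\to-\infty$. It is defined on $\R$, and the
following hold with constants $c,C>0$ independent of $R$ and $q$.
\begin{enumerate}
\item[(a)] For $t\le1$ it is within $C/R$ of the spherical solution, and
$y+|\cos\sigma|_{1,t}+|\sigma'|_{0,t}\le Ce^{t/4}$.
\item[(b)] For $t\ge0$ we have $c/R\le y<\cos\sigma$, $\ \cos\sigma\ge cR^{-1/2}$
and $x\ge c(R+t)/\log R$.
\item[(c)] For all $t$ we have $|\sigma'|\le1+C/R$ and $|\sigma'|_{2,t}\le C$.
\end{enumerate}
\end{lem}

The next lemma controls the part of $\Pi$ that is not rotational. A function on
$\R\times S^1$ is called \emph{symmetric} if
$u(t,-\varphi)=u(t,\pi-\varphi)=u(t,\varphi)$. We write $\bar u(t)$ for its mean
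over $S^1$.

\begin{lem}\label{cylinder}
Let $R$ be large, and let $a(t),P(t)$ satisfy $|a|\le1$, $P\le3.1$ and
$|a|_{0,t}+|P|_{0,t}\le K$. If $f$ is symmetric and $|f|_{0,t}\le W(t)$ for all
$t$, then
\[
u_{tt}+2au_t+u_{\varphi\varphi}+Pu-4\bar u=f
\]
has exactly one bounded symmetric solution, and $|u|_{2,t}\le C(K)W(t)$.
\end{lem}

Gluing constructions normally require precise information on the Jacobi operator
$L=\Delta+|A|^2$ of each piece. We have none for $\T_R$. The main observation of
this paper is that no such information is needed after multiplying by a Euclidean
space of large enough dimension.

Let $M\subset\R^{d+1}$ be a cmc hypersurface of bounded geometry and let
$N=M\times\R^k$. Choose a small $\delta>0$ and a maximal $\delta$-separated set
$\{m_i\}$ in $M$. Cover $N$ by the cells
\[
Q_{ib}=B_{2\delta}(m_i)\times\big(b+(-1,1)^k\big),\qquad b\in\mathbf Z^k .
\]
For an array $c=(c_{ib})$ put
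$\|c\|_\gamma=\big(\sum_b(\sum_ic_{ib}^2)^{\gamma/2}\big)^{1/\gamma}$. H\"older's
inequality gives
\begin{equation}\label{product}
\|cc'\|_{3/2}\le\|c\|_3\,\|c'\|_3 .
\end{equation}
Let $\cX_N$ and $\cY_N$ be the Banach spaces of functions on $N$ with the norms
\[
\|u\|_{\cX_N}=\big\|\big(\|u\|_{C^{2,\alpha}(Q_{ib})}\big)\big\|_3,\qquad
\|f\|_{\cY_N}=\big\|\big(\|f\|_{C^{0,\alpha}(Q_{ib})}\big)\big\|_{3/2}.
\]
By \eqref{product}, quadratic expressions in an element of $\cX_N$ belong to
$\cY_N$.

\begin{prop}\label{dispersive}
Let $k\ge7$.
\begin{enumerate}
\item[(a)] There is a bounded linear map $G_N:\cY_N\to\cX_N$ with $LG_Nf=f$.
\item[(b)] Suppose that $M$ has nonzero mean curvature. Let $j$ be an isometry of
$\R^{d+1}$ that preserves $M$ and has a fixed point, and let
$J(m,\zeta)=(jm,-\zeta)$ on $M\times\R^k$. Then the space $\cJ$ of $J$-invariant
solutions of $L\psi=0$ in $\cX_N$ is infinite dimensional.
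\end{enumerate}
\end{prop}

This proposition yields a gluing theorem. Write the points of $\R^{n+1}$ as
$(\xi,\eta)\in\R^n\times\R$. Let $B$ be the closed unit ball, $S=\partial B$ and
$p=(0,1)$. Put
\[
J(\xi,\eta)=(-\xi,\eta),\qquad \iota(\xi,\eta)=(O\xi,-\eta),
\]
where $O$ is an orthogonal map with $O^2=I$.

\begin{thm}\label{gluing}
Let $N=M\times\R^k\subset\R^{n+1}$ have mean curvature $n$ and bounded geometry,
where $k\ge7$ and $\R^k$ is spanned by the last $k$ coordinates of $\xi$. Suppose
that $JN=N$, that $N\cap B=\{p\}$, that the outward normal of $N$ at $p$ points
into $B$, and that $\operatorname{dist}(N,\iota N)>0$.

Then there are properly embedded hypersurfaces with mean curvature $n$ and bounded
second fundamental form, diffeomorphic to the connected sum of $N$, $S$ and
$\iota N$ at the points $p$ and $-p$. Outside a compact set, each consists of two
normal graphs, over translates of $N$ and $\iota N$, of functions that tend to
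zero. They form a family parametrized continuously and injectively by a ball of
$\cJ$.
\end{thm}

The inequality $k\ge7$ is the only source of the restriction $n\ge10$ in Theorem
\ref{main}. We do not know whether the two-end theorem holds for $3\le n\le9$.

Several ideas in the proofs come from earlier work. The reduction to an orbit
space follows Hsiang \cite{Hs}. Chains of spheres that start at a point, with
necks governed by a flux formula, were constructed in Riemannian manifolds by
Butscher and Mazzeo \cite{BM}. There the gradient of the scalar curvature plays
the role that the length of the orbits plays here. Gluing with catenoidal necks
goes back to Kapouleas \cite{Ka} and to Mazzeo, Pacard and Pollack \cite{MPP}, and
the use of the symmetry $J$ on a neck appears in \cite{BP}. Dispersive estimates
on a product that use only $L^2$ on one factor are due to Tzvetkov and Visciglia
\cite{TV}. Small solutions of nonlinear Helmholtz equations were obtained from the
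resolvent estimates of \cite{KRS} in \cite{Gu,Ma}.

\section{Proof of the results}

We use without comment the maximum principle, the Schauder estimates and the
regularity theory of \cite{GT}. In the first three proofs, constants do not depend
on $R$ unless we say so.

\medskip
\noindent{\bf Proof of Lemma \ref{profile}:}
Put $\beta=\frac\pi2-\sigma$. With the given conditions at $-\infty$, the system is
equivalent to
\begin{gather*}
y(t)=2\exp\Big(t+\int_{-\infty}^t(\cos\beta-1)\Big),\qquad
x(t)=R+\int_{-\infty}^ty\sin\beta,\\
\beta(t)=\int_{-\infty}^te^{s-t}
\Big(\beta-\sin\beta+2y+\frac yx\cos\beta-q\Big)(s)\,ds .
\end{gather*}
Insert the first two formulas in the third. If $|\beta|\le e^{t/4}$, the right side
is $O(e^{3t/4})+O(R^{-7/4}e^{t/4})$. For $t_1$ larger than an absolute constant it
is a contraction, with factor $O(e^{-t_1/2})$, of the unit ball of the norm
$\sup_{t\le-t_1}e^{-t/4}|\beta|$. This gives existence and uniqueness near
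$-\infty$. The terms $\frac yx\cos\beta-q$ are $O(1/R)$ in this norm. Hence the
solution is within $C/R$ of the spherical one for $t\le-t_1$, and by Gronwall's
inequality also for $t\le2$. The remaining bounds in (a) follow from \eqref{ode}
and its derivative.

Now consider the flux $\tau=y\cos\sigma-y^2$, which tends to $0$ at $-\infty$. By
\eqref{ode},
\begin{equation}\label{flux}
\tau'=\frac{(y\sin\sigma)^2}{x}-q\,y\sin\sigma
\ \ge\ \frac{(y\sin\sigma)^2}{2x}-\frac{xq^2}2 .
\end{equation}
Together with (a), this gives $\tau(0)\ge c/R-CR^{-5/2}$. As long as $t\ge0$ and
$\tau>0$ we have $0<y<\cos\sigma$, so $0<x'<1$ and $x\le R+2+t$. Therefore
\[
\tau(t)\ge\tau(0)-C\int_0^\infty(R+s)^{-5/2}ds\ge c/R-CR^{-3/2}.
\]
For large $R$ the solution thus exists for all $t\ge0$, and $\tau\ge c/R$ with a
smaller $c$. It follows that $c/R\le y<\cos\sigma$ and
$\cos\sigma=y+\tau/y\ge2\sqrt\tau\ge cR^{-1/2}$.

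To bound $x$ from below, choose $\Lambda=C\log R$ such that
$\ell=\Lambda+\log y$ lies in $[1,\Lambda]$ for $t\ge0$. We have
$\ell'=\sin\sigma$ and
\[
\ell''=\cos^2\sigma-2x'-\frac{x'}x\sin\sigma+q\cos\sigma
\ge\cos^2\sigma-3x'-|q| .
\]
Hence $(\ell\ell')'\ge1-\Lambda(3x'+|q|)$. Since $|\ell\ell'|\le\Lambda$ and
$\int_0^\infty|q|\le1$, integration gives $x(t)\ge x(0)-1+t/(3\Lambda)$. This
completes the proof of (b).

Finally, $|\cos\sigma-2y|\le1$ for $t\ge0$, because $0<y<\cos\sigma$. For $t\le0$
it is at most $1+C/R$ by (a). Now (c) follows from \eqref{ode} and its
derivatives. \eop

\noindent{\bf Proof of Lemma \ref{cylinder}:}
A symmetric function has only the Fourier modes $\cos2j\varphi$, so
\[
\int_{S^1}(u_\varphi^2+4\bar u^2)\ge4\int_{S^1}u^2 .
\]
Let $u$ be a bounded symmetric solution and $\mu(t)=\|u(t,\cdot)\|_{L^2(S^1)}$.
Where $\mu>0$ we have $\mu\mu'=\int uu_t$ and $\mu\mu''\ge\int uu_{tt}$.
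Multiplying the equation by $u$ and integrating over $S^1$, we get
\[
\mu''+2a\mu'-\tfrac9{10}\mu\ge-\|f(t,\cdot)\|_{L^2(S^1)}\ge-CW .
\]
Fix $t_0$ and let $h(t)=\cosh\frac{t-t_0}3$. Then
\[
h''+2ah'-\tfrac9{10}h\le\big(\tfrac19+\tfrac23-\tfrac9{10}\big)h
=-\tfrac{11}{90}h,\qquad
W(t)\le e^{|t-t_0|/4}W(t_0)\le2W(t_0)h(t).
\]
If $C'$ is large, $\mu-C'W(t_0)h$ has no positive maximum. It tends to $-\infty$ at
both ends, so $\mu(t_0)\le C'W(t_0)$. With $f=0$ the same argument proves
uniqueness.

The mean $\bar u$ solves an ordinary differential equation, which gives
$|\bar u|_{2,t}\le CW(t)$. The Schauder estimates then give
$|u|_{2,t}\le CW(t)$. The bound for $\mu$ also holds for the Dirichlet problem on
$[-T,T]\times S^1$, which is therefore solvable by the Fredholm alternative.
Letting $T\to\infty$ proves existence. \eop

\noindent{\bf Proof of Proposition \ref{twizzler}:}
\emph{The reduced equation.} The map $\Phi$ is an injective local diffeomorphism
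on $\{x>0,\ |z|<\pi\}$. It pulls the Euclidean metric back to
\[
(1+x^2)\Big(ds+\frac{dz}{1+x^2}\Big)^2+g,\qquad
g=dx^2+dz^2+dw^2-\frac{dz^2}{1+x^2}.
\]
By the first variation formula, the mean curvature of $\Phi(\R\times\Pi)$ is
\[
\mathbf H=H_g+\nu_g\big(\log\sqrt{1+x^2}\big),
\]
where $H_g$ and $\nu_g$ are the mean curvature and the unit normal of $\Pi$ in the
metric $g$. We must solve $\mathbf H=2$.

Let $\mathcal K$ be the set of symmetric functions $u$ with $|u|_{2,t}\le W(t)$ for
all $t$. It is convex, and compact in the topology of $C^2_{\rm loc}$. For
$u\in\mathcal K$, take the solution of Lemma \ref{profile} with
\[
q=-4\bar u ,
\]
and define
\begin{gather*}
X_0=(x,\ y\cos\varphi,\ y\sin\varphi),\qquad
\nu_0=(-\sin\sigma,\ \cos\sigma\cos\varphi,\ \cos\sigma\sin\varphi),\\
X=X_0+yu\,\nu_0 .
\end{gather*}
The Euclidean metric induced by $X_0$ is $y^2(dt^2+d\varphi^2)$, and its principal
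curvatures are $\cos\sigma/y$ and $-\sigma'/y$. If $L_0$ is its Jacobi operator,
then
\[
yL_0(yu)=u_{tt}+2\sin\sigma\,u_t+u_{\varphi\varphi}+Pu,\qquad
P=1+\sigma'\cos\sigma+\sigma'^2 .
\]
By Lemma \ref{profile}(c), $P\le3.1$ for large $R$.

\emph{The error term.} Fix $t$ and dilate by $1/y(t)$ about $(x(t),0,0)$. On
$[t-1,t+1]\times S^1$ the dilated $X_0$ is uniformly nondegenerate, because
$|y'|\le y$. It is uniformly bounded in $C^{4,\alpha}$, by Lemma \ref{profile}(c).
Put $m(t)=\min\{1,e^{t/4}\}$. The second fundamental form of the dilated $X$ is
$O(m)$ in $C^{0,\alpha}$, by Lemma \ref{profile}(a) and (c). The dilated metric $g$
differs from the Euclidean one by $O(x^{-2})$, and its derivatives are
$O(yx^{-3})$. Writing $H_e$ for the Euclidean mean curvature, we obtain, in the
norm $|\cdot|_{0,t}$,
\begin{align*}
yH_e(X)&=\cos\sigma-\sigma'-yL_0(yu)+O(W^2),\\
y\,(H_g-H_e)(X)&=O(x^{-2}m),\\
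y\,\nu_g\big(\log\sqrt{1+x^2}\big)&=-\frac yx\sin\sigma+O(W/R+x^{-2}m).
\end{align*}
Add these equations and use \eqref{ode}. The result is
\begin{equation}\label{expansion}
y\,(\mathbf H(X)-2)=-\mathcal L_uu+E(u),
\end{equation}
where
\[
\mathcal L_uv=v_{tt}+2\sin\sigma\,v_t+v_{\varphi\varphi}+Pv-4\bar v .
\]
Lemma \ref{profile}(a) and (b) give $x^{-2}m\le CR^{-1/4}(\log R)^2\,W$. Hence
\[
|E(u)|_{0,t}\le CR^{-1/5}W(t).
\]
The function $E(u)$ is symmetric, because $g$ is invariant under $z\mapsto-z$ and
$w\mapsto-w$.

\emph{The fixed point.} Let $\mathcal T(u)$ be the bounded symmetric solution of
$\mathcal L_uv=E(u)$. By Lemma \ref{cylinder}, $\mathcal T$ maps $\mathcal K$ into
itself when $R$ is large.

To see that $\mathcal T$ is continuous, let $u_j\to u$ in $\mathcal K$. Every
subsequential limit of the corresponding solutions of \eqref{ode} satisfies the
integral equations in the proof of Lemma \ref{profile} with $q=-4\bar u$, by
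dominated convergence. So these solutions converge locally to the one associated
with $u$. Every subsequential limit of $\mathcal T(u_j)$ is then a bounded
symmetric solution of $\mathcal L_uv=E(u)$, and so equals $\mathcal T(u)$. The
Schauder--Tychonoff theorem gives a fixed point $u$, and $\mathbf H(X)=2$ by
\eqref{expansion}.

\emph{Embeddedness.} Each curve $X(\cdot,\varphi)$ lies in its own meridian
half-plane. Its coordinates there are $X_1=x-yu\sin\sigma$ and
$\rho=y(1+u\cos\sigma)\in(0,\frac54)$, and
\begin{equation}\label{monotone}
\partial_tX_1=y\,(\cos\sigma+O(W)),\qquad \partial_t\rho=y\,(\sin\sigma+O(W)).
\end{equation}
Since $W\le R^{-7/4}$, Lemma \ref{profile} shows that $X_1$ increases to infinity
on $[-1,\infty)$. It also shows that $\rho$ increases on $(-\infty,-\frac12]$, and
that $X_1(t,\varphi)<X_1(-\frac12,\varphi)$ for $t\le-1$. Hence $X$ is injective.
Let $\Pi$ be its image together with the point $(R,0,0)$.

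\emph{The tip.} The part $t\le-1$ contains a graph $x=F(z,w)$ over
$\{0<\rho<\frac12\}$. There $\rho$ is comparable to $e^t$, so
$|\nabla F|\le C\rho^{1/4}$ and $|\nabla^2F|\le C\rho^{-3/4}$. Thus $F-R$ is
uniformly bounded in $C^{1,1/4}$ on the whole disk. The equation $\mathbf H=2$ is
the Euler--Lagrange equation of weighted area minus twice weighted volume. It is
therefore elliptic and in divergence form, and it holds weakly across the origin
because $\nabla F$ is bounded. So $F$ is smooth, with $C^3$ bounds for $F-R$ on
$\{\rho\le\frac14\}$ that are independent of $R$.

As $R\to\infty$, $F-R$ converges uniformly to $1-\sqrt{1-\rho^2}$, and hence in
$C^2$ on $\{\rho\le\frac14\}$. For large $R$ it is convex there, and it vanishes
with its gradient at the origin. By Lemma \ref{profile}(a) and \eqref{monotone},
$x>R$ on the rest of $\Pi$. Therefore $\Pi$ is a smooth, properly embedded plane in
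the stated region, and $\T_R$ is a properly embedded copy of $\R^3$. Its symmetry
follows from that of $\Pi$ under $(z,w)\mapsto(-z,-w)$.

\emph{Bounded geometry.} Now fix $R$. For $t\ge0$, both $y$ and $\partial_tX_1$ are
bounded below. Hence $\Pi$ has bounded curvature, and points of $\Pi$ that are
close in space are uniformly close in $\Pi$. Near a point with $x=x_0\ge R$, the
map $\Phi$ has uniform bounds, and is uniformly nondegenerate, in the variables
$(x_0s,x,z,w)$. Since $|z|\le\frac54<\pi$, different turns of the screw motion stay
a definite distance apart. So $\T_R$ has the same two properties as $\Pi$, and
together they give a tubular neighborhood of fixed radius. \eop

\noindent{\bf Proof of Proposition \ref{dispersive}:}
Let $\cH=L^2(M)$, and let $\zeta$ denote the variable in $\R^k$. We have
$L=L_M+\Delta_\zeta$. The operator $L_M=\Delta_M+|A|^2$ is self-adjoint on $\cH$,
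because $M$ is complete and $A$ is bounded. Thus
$e^{itL}=e^{itL_M}\otimes e^{it\Delta_\zeta}$ is unitary on $L^2(\R^k;\cH)$. The
first factor is unitary on $\cH$, and the kernel of the second has modulus
$(4\pi|t|)^{-k/2}$. Interpolating the resulting $L^1\to L^\infty$ bound with the
$L^2$ bound gives
\begin{equation}\label{decay}
\|e^{itL}f\|_{L^3(\R^k;\cH)}\le C|t|^{-k/6}\|f\|_{L^{3/2}(\R^k;\cH)} .
\end{equation}

Let $f\in\cY_N$. Its norms in $L^2(N)$ and in $L^{3/2}(\R^k;\cH)$ are at most
$C\|f\|_{\cY_N}$. Put
\[
u_T=-i\int_0^Te^{itL}f\,dt,\qquad\text{so that}\qquad Lu_T=f-e^{iTL}f .
\]
We have $\|u_1\|_{L^2(N)}\le\|f\|_{L^2(N)}$. Since $k/6>1$, \eqref{decay} shows that,
as $T\to\infty$, $u_T-u_1$ converges in $L^3(\R^k;\cH)$ and $e^{iTL}f$ tends to zero
there. Therefore $G_Nf=u=\operatorname{Re}\lim u_T$ solves $Lu=f$ in the sense of
distributions. Moreover, $u$ is the sum of a function in $L^2(N)$ and a function in
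$L^3(\R^k;\cH)$, each of norm at most $C\|f\|_{\cY_N}$.

Let $Q'_{ib}$ be the cell $Q_{ib}$ with its dimensions doubled. These cells have
bounded overlap in each of the two factors. The decomposition of $u$, the
inclusion $\ell^2\subset\ell^3$ and H\"older's inequality give
$\|(\|u\|_{L^2(Q'_{ib})})\|_3\le C\|f\|_{\cY_N}$. By bounded geometry, the interior
estimate
\begin{equation}\label{schauder}
\|u\|_{C^{2,\alpha}(Q_{ib})}\le
C\big(\|u\|_{L^2(Q'_{ib})}+\|f\|_{C^{0,\alpha}(Q'_{ib})}\big)
\end{equation}
holds with a uniform constant. Taking $\|\cdot\|_3$ of both sides, and using
$\|\cdot\|_3\le\|\cdot\|_{3/2}$, proves (a).

For (b), let $o$ be a fixed point of $j$ and $\phi(m)=e^{-\kappa|m-o|}$. The
tubular neighborhood shows that $M$ has polynomial volume growth in Euclidean
balls, so $\phi\in H^1(M)$. If $H\ne0$ is the mean curvature and $\kappa^2<H^2/d$,
then
\[
\int_M\big(|A|^2\phi^2-|\nabla\phi|^2\big)\ge(H^2/d-\kappa^2)\int_M\phi^2>0 .
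\]
Hence the spectral projection $\phi_I$ of $\phi$ is nonzero for some compact
interval $I\subset(0,\infty)$. It is $j$-invariant.

For a smooth even function $a$ on $S^{k-1}$, put
$F_a(\zeta)=\int_{S^{k-1}}a(\omega)\cos(\omega\cdot\zeta)\,d\omega$. Then
$\Delta F_a=-F_a$, and $|F_a|\le C_a(1+|\zeta|)^{-(k-1)/2}$ by stationary phase. By
the spectral theorem,
\[
\psi_a(\cdot,\zeta)=F_a\big(\sqrt{L_M}\,\zeta\big)\phi_I
\]
is a $J$-invariant solution of $L\psi=0$ in $L^3(\R^k;\cH)$. By \eqref{schauder} it
belongs to $\cX_N$. If $\psi_a=0$, then $F_a(\sqrt\lambda\,\zeta)$ vanishes for
some $\lambda\in I$ and all rational $\zeta$. Then $F_a=0$, and so $a=0$. Thus the
linear map $a\mapsto\psi_a$ is injective. \eop

\noindent{\bf Proof of Theorem \ref{gluing}:}
Note that $n\ge8$. In this proof constants do not depend on the small parameter
$\eps$.

\emph{The approximate solution.} Fix a small $r_0$. Near $p$, for $|\xi|\le2r_0$,
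the hypersurfaces $N$ and $S$ are graphs $\eta=1+f_+(\xi)$ and $\eta=1+f_-(\xi)$.
The functions $f_\pm$ are even and $O(|\xi|^2)$, and $f_+\ge f_-$. The catenoid
$\cC$ is the minimal hypersurface
\[
\eta=\pm\big(h-\gamma(|\xi|)\big),\quad|\xi|\ge1,\qquad
\gamma(r)=\int_r^\infty\frac{ds}{\sqrt{s^{2n-2}-1}}=O(r^{2-n}),\quad h=\gamma(1).
\]
Put $r_\eps=\eps^{(n-1)/n}$. Let $\chi$ be a cutoff function of $|\xi|/r_\eps$ that
equals $0$ for $|\xi|\le r_\eps$ and $1$ for $|\xi|\ge2r_\eps$. Translate $N$ by
$(0,2h\eps)$, and replace the two graphs over $\{|\xi|\le r_0\}$ by the neck
\begin{align*}
\eta&=1+2h\eps+\chi f_+-(1-\chi)\,\eps\gamma(|\xi|/\eps),\\
\eta&=1+\chi f_-+(1-\chi)\,\eps\gamma(|\xi|/\eps),\qquad\eps\le|\xi|\le r_0 .
\end{align*}
Do the $\iota$-symmetric construction at $-p$. We obtain a hypersurface
$\Sigma_\eps$ invariant under $J$ and $\iota$. The outward normals of the three
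pieces extend to a unit normal of $\Sigma_\eps$.

For $|\xi|\ge2\eps$ the two sheets of a neck are at vertical distance at least
$2(h-\gamma(2))\eps$. Away from the necks, the three pieces are a fixed distance
apart. Hence $\Sigma_\eps$ has an embedded tubular neighborhood of radius $c\eps$.

Put $r=|\xi|$ on the necks and $r=r_0$ elsewhere. Define $r$ in the same way on
$N\setminus\{p\}$ and $S\setminus\{\pm p\}$, and put $r=|\xi|$ on all of $\eps\cC$.
On each of these four hypersurfaces, let $[v]_j(x)$ be the $C^{j,\alpha}$ norm of
$v$ on a ball of small fixed radius about $x$, in the metric rescaled by
$r(x)^{-2}$. The geometry of these rescaled balls is uniformly controlled.

The \emph{core} of $\Sigma_\eps$ is the union of the necks and the spherical part.
The core of $N\setminus\{p\}$ is $\{r<r_0\}$, and the other two hypersurfaces are
their own cores. Define
\begin{align*}
\|v\|_\cX&=\sup_{\rm core}r[v]_2+
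\Big\|\Big(\sup_{Q_{ib}\setminus{\rm core}}[v]_2\Big)\Big\|_3,\\
\|f\|_\cY&=\sup_{\rm core}r^3[f]_0+
\Big\|\Big(\sup_{Q_{ib}\setminus{\rm core}}[f]_0\Big)\Big\|_{3/2},
\end{align*}
omitting the second terms on $\eps\cC$ and $S$. All functions are taken to be
$J$-invariant. On $S$ and $\Sigma_\eps$ they are also taken to be
$\iota$-invariant, so the cells of $\iota N$ need not be counted.

Let $H_\eps$ be the mean curvature of $\Sigma_\eps$. It equals $0$ for
$r\le r_\eps$ and $n$ for $r\ge2r_\eps$. In between, $[H_\eps]_0\le C$, because
$\eps^{n-1}r_\eps^{2-n}=r_\eps^2$. Thus
\begin{equation}\label{error}
\|H_\eps-n\|_\cY\le Cr_\eps^3 .
\end{equation}

\emph{The Jacobi operator of the catenoid.} We claim that $L:\cX\to\cY$ is
invertible on $\eps\cC$, with inverse $G_{\rm in}$ bounded independently of $\eps$.
By scaling we may take $\eps=1$. The distance $\varrho$ to the origin is comparable
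to $r$, and minimality gives
\begin{equation}\label{barrier}
\Delta\varrho^{-a}=-a\varrho^{-a-2}\big(n-(a+2)|\nabla\varrho|^2\big)
\le-a(n-2-a)\varrho^{-a-2}\qquad(a>0).
\end{equation}
With the barrier $\varrho^{-1}$ we see that $\Delta:\cX\to\cY$ is an isomorphism.
Since $|A|^2=O(r^{-2n})$, $L$ is a compact perturbation of $\Delta$. It is enough
to prove that $L$ is injective.

Let $Lv=0$ with $v\in\cX$. The barrier $\varrho^{3-n}$ gives $v=O(r^{3-n})$, and
then $\nabla v=O(r^{2-n})$. This decay justifies integration by parts. Expand $v$
in spherical harmonics of $\xi/|\xi|$.
\begin{itemize}
\item The Jacobi fields of degree $0$ are spanned by those of the vertical
translation and of the dilation. The first has opposite nonzero limits at the two
ends, and the second has equal nonzero limits. No nontrivial combination decays
at both ends.
\item Degree $1$ is excluded by $J$-invariance.
\item The horizontal translations give a positive solution of the radial equation
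of degree $1$, namely the length of the horizontal part of $\nu$. Hence
$\int(|\nabla\phi|^2+(n-1)r^{-2}\phi^2-|A|^2\phi^2)\ge0$ for radial $\phi$. If
$\phi$ is the coefficient in $v$ of a harmonic with eigenvalue $\lambda>n-1$, the
same integral with $\lambda$ in place of $n-1$ vanishes. So $\phi=0$.
\end{itemize}
This proves the claim.

\emph{The Jacobi operators of $N$ and $S$.} We claim that $L:\cX\to\cY$ has a
bounded right inverse $G_{\rm out}$ on $N\setminus\{p\}$ and on
$S\setminus\{\pm p\}$. Let $\varrho$ now be the distance to $p$. The computation
\eqref{barrier} acquires only terms of lower order, so
$L\varrho^{-a}\le-\varrho^{-a-2}$ near $p$ for $a=1,2$.

Given $f\in\cY$, exhaust a small punctured ball about $p$ by annuli and use the
barrier $\varrho^{-1}$. We get a solution of $Lv_0=f$ that vanishes on the outer
boundary and satisfies $r[v_0]_2\le C\|f\|_\cY$ near $p$. It is unique, by
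comparison with $\varrho^{-2}$, and so it depends linearly on $f$. Multiply $v_0$
by a fixed cutoff function, do the same at $-p$ on $S$, and call the result $v_1$.
Then $f-Lv_1$ vanishes near the punctures.

On $N$ we solve for this remainder with Proposition \ref{dispersive}(a), and
average over $J$. On $S$ the operator is $\Delta+n$. It is invertible on invariant
functions, since no nonzero linear function is invariant under both $J$ and
$\iota$. This proves the claim.

\emph{The Jacobi operator of $\Sigma_\eps$.} The part $r\ge\eps^{3/4}$ of
$\Sigma_\eps$ is isometric, by translations, to the corresponding part of
$N\cup S\cup\iota N$, because $2r_\eps<\eps^{3/4}$. Identify the part
$r\le\eps^{1/4}$ of a neck with the corresponding part of $\eps\cC$, using the
coordinate $\xi$. The two coincide for $r\le r_\eps$. For
$r_\eps\le r\le\eps^{1/4}$ both consist of graphs whose gradients are $o(1)$, with
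all their rescaled derivatives. So their Jacobi operators differ there by $o(1)$,
as maps from $\cX$ to $\cY$.

Use a cutoff function to write $f=f_{\rm in}+f_{\rm out}$, with $f_{\rm in}$
supported in $\{r\le2\eps^{1/2}\}$ and $f_{\rm out}$ in $\{r\ge\eps^{1/2}\}$. Choose
functions $\beta_{\rm in},\beta_{\rm out}$ of $\log r/\log\eps$ such that
\begin{align*}
\beta_{\rm in}&=1\ \text{ for }r\le2\eps^{1/2},&
\beta_{\rm in}&=0\ \text{ for }r\ge\eps^{1/4},\\
\beta_{\rm out}&=1\ \text{ for }r\ge\eps^{1/2},&
\beta_{\rm out}&=0\ \text{ for }r\le\eps^{3/4},
\end{align*}
and $r^j|\nabla^j\beta|\le C/|\log\eps|$ for $j=1,2,3$. Their commutators with $L$
are supported in the core, and have norm $O(1/|\log\eps|)$ from $\cX$ to $\cY$.
Therefore
\[
G_0f=\beta_{\rm in}G_{\rm in}f_{\rm in}+\beta_{\rm out}G_{\rm out}f_{\rm out}
\]
is uniformly bounded and satisfies $\|LG_0f-f\|_\cY=o(1)\|f\|_\cY$. For small
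$\eps$, the operator $G=G_0(LG_0)^{-1}$ is a uniformly bounded right inverse of $L$
on $\Sigma_\eps$.

\emph{The nonlinear problem.} The mean curvature of the normal graph of $v$ over
$\Sigma_\eps$ is $H_\eps-Lv+\mathcal Q(v)$, where $\mathcal Q(0)=0$. By Taylor's
formula in the rescaled balls, if $[v]_2,[v']_2\le cr$ then
\[
[\mathcal Q(v)-\mathcal Q(v')]_0\le Cr^{-3}\big([v]_2+[v']_2\big)[v-v']_2 .
\]
Use $r\ge\eps$ on the core and \eqref{product} outside it. For
$\|v\|_\cX,\|v'\|_\cX\le c\eps^2$ we get
\begin{equation}\label{quadratic}
\|\mathcal Q(v)-\mathcal Q(v')\|_\cY\le
C\eps^{-2}\big(\|v\|_\cX+\|v'\|_\cX\big)\|v-v'\|_\cX .
\end{equation}

Let $\psi\in\cJ$ with $\|\psi\|_{\cX_N}\le r_\eps^3$. Extend it to $\iota N$ by
symmetry and to $S$ by zero. The commutator estimate gives
$\|L(\beta_{\rm out}\psi)\|_\cY=o(1)\|\psi\|_{\cX_N}$. The graph of
$v=\beta_{\rm out}\psi+Gf$ has mean curvature $n$ if and only if
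\begin{equation}\label{fixed}
f=H_\eps-n-L(\beta_{\rm out}\psi)+\mathcal Q(\beta_{\rm out}\psi+Gf).
\end{equation}
We have $\eps^{-2}r_\eps^3=\eps^{1-3/n}\to0$. By \eqref{error} and
\eqref{quadratic}, for a fixed large $C_1$ and small $\eps$, the right side of
\eqref{fixed} is a contraction of the ball $\|f\|_\cY\le C_1r_\eps^3$. Let $f_\psi$
be its fixed point and $v_\psi$ the corresponding function.

Everywhere on $\Sigma_\eps$ we have
$[v_\psi]_2\le Cr_\eps^3/r\le C\eps^{2-3/n}=o(\eps)$. So the graph of $v_\psi$ lies
in the tubular neighborhood of $\Sigma_\eps$. It is properly embedded, is
diffeomorphic to $\Sigma_\eps$, and has bounded second fundamental form. It is
smooth by elliptic regularity. The function $v_\psi$ tends to zero at infinity
because $\|v_\psi\|_\cX<\infty$.

It remains to compare two parameters $\psi$ and $\psi'$. Equations
\eqref{quadratic} and \eqref{fixed} give
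$\|f_\psi-f_{\psi'}\|_\cY=o(1)\|\psi-\psi'\|_{\cX_N}$. As $r_0$ is small, the
maximum principle bounds a Jacobi field of $N$ on the core by its boundary values.
Hence $\|\beta_{\rm out}\psi\|_\cX$ is comparable to $\|\psi\|_{\cX_N}$ on $\cJ$,
uniformly in $\eps$. So $\psi\mapsto v_\psi$ is bi-Lipschitz. Different functions
have different graphs inside the tubular neighborhood, and the proof is complete.
\eop

\noindent{\bf Proof of Theorem \ref{main}:}
Let $k=n-3\ge7$, take $R>\max\{n,100\}$ large, and let $N=\T_R\times\R^k$. It has
mean curvature $2$ and is diffeomorphic to $\R^n$. Let $B$ be the closed ball with
radius $\frac n2$ and center $(R-\frac n2,0,\dots,0)$. Let $p=(R,0,\dots,0)$, and
put
\begin{align*}
J(x_1,x_2,x_3,x_4,\zeta)&=(x_1,-x_2,-x_3,-x_4,-\zeta),\\
\iota(x_1,x_2,x_3,x_4,\zeta)&=(2R-n-x_1,\ x_4,\ x_3,\ x_2,\ \zeta).
\end{align*}
By Proposition \ref{twizzler}, $JN=N$ and the outward normal at $p$ points into
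$B$. On $N$ we have $x_1^2+x_2^2\ge R^2$, while on $B\setminus\{p\}$ we have
$x_1^2+x_2^2<R^2$. So $N\cap B=\{p\}$.

We claim that $\operatorname{dist}(N,\iota N)\ge\frac1{10}$; see Figure
\ref{placement}. Suppose that $P,P'\in N$ and $|P-\iota P'|<\frac1{10}$. Since
$|x_4|\le\frac54$ on $N$, both points have $|x_2|<2$. Moreover,
\begin{equation}\label{close}
|x_3(P)-x_3(P')|<\tfrac1{10},\qquad|x_1(P)+x_1(P')-(2R-n)|<\tfrac1{10}.
\end{equation}
A point $(\Phi(s,x,z,w),\zeta)$ of $N$ with $|x_2|<2$ has $|\sin s|<2/R$. It is
therefore of one of two types:
\begin{align*}
&x_1>R-\tfrac1{10}&&\text{and}&&\operatorname{dist}(x_3,2\pi\mathbf Z)<1.35,\\
&x_1<-R+\tfrac1{10}&&\text{and}&&\operatorname{dist}(x_3,\pi+2\pi\mathbf Z)<1.35 .
\end{align*}
Since $2(1.35)+\frac1{10}<\pi$, the first inequality in \eqref{close} forces $P$
and $P'$ to have the same type. Then $|x_1(P)+x_1(P')|>2R-\frac15$, which
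contradicts the second inequality. This proves the claim.

Move the center of $B$ to the origin, dilate by $2/n$, and let $\eta$ be the first
coordinate. The hypotheses of Theorem \ref{gluing} now hold. The resulting
hypersurfaces are diffeomorphic to $\R^n\#S^n\#\R^n=S^{n-1}\times\R$. Their
parameter space $\cJ$ is infinite dimensional by Proposition \ref{dispersive}(b).

Each end is asymptotic to a translate of $N$ or of $\iota N$. Both contain affine
$k$-planes, so neither end stays at a bounded distance from a line. Finally, $x$
takes every value in $[R,\infty)$ on $\Pi$. Hence $N$ is at bounded Hausdorff
distance from the hyperplane $\{x_4=0\}$, and $\iota N$ is at bounded Hausdorff
distance from $\{x_2=0\}$. A half-space containing one of our hypersurfaces would
have its boundary parallel to both hyperplanes, which is impossible. \eop

\section{A program using Mathematica}

The code below integrates \eqref{ode} with $q=0$ and plots the profile curve
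sketched in Figure \ref{beads}, together with the flux $\tau$. By \eqref{flux},
$\tau$ is increasing in this case. The code is only an illustration. It has not
been run, and no proof depends on it.

{\small
\begin{verbatim}
R = 50; t0 = -6; t1 = 80;
sol = First[NDSolve[{x'[t] == y[t] Cos[s[t]], y'[t] == y[t] Sin[s[t]],
    s'[t] == Cos[s[t]] - 2 y[t] - y[t] Sin[s[t]]/x[t],
    x[t0] == R + 1 + Tanh[t0], y[t0] == Sech[t0],
    s[t0] == -ArcSin[Tanh[t0]]}, {x, y, s}, {t, t0, t1}]];
ParametricPlot[Evaluate[{{x[t], y[t]}, {x[t], -y[t]}} /. sol], {t, t0, t1}]
Plot[Evaluate[(y[t] Cos[s[t]] - y[t]^2) /. sol], {t, t0, t1}]
\end{verbatim}}

\end{document}
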